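# The sandpile density conjecture fails on $\mathbb Z^d$ in all high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $d$, the abelian sandpile on $\mathbb Z^d$ with independent Poisson heights of mean $d+c/\sqrt d$ stabilizes almost surely, where $c>0$ is an absolute constant. The same holds with high probability on large tori. The stationary density is $d+O(1/d)$, so the threshold density is strictly larger than the stationary density.

## 1. Introduction

In the abelian sandpile on $\mathbb Z^d$, a site holding at least $2d$ particles may *legally topple*, sending one particle to each neighbour. A configuration *stabilizes* if each site topples only finitely often.

Following Fey, Levine and Wilson [FLW], the *threshold density* $\zeta_c(\mathbb Z^d)$ is the supremum of those $\lambda$ for which the i.i.d. Poisson($\lambda$) configuration stabilizes almost surely. On the torus $\mathbb Z_N^d$, with the Poisson configurations coupled monotonically in $\lambda$, $\zeta_c(\mathbb Z_N^d)$ is the expected value of the $\lambda$ at which stabilization first fails. The *stationary density* $\zeta_s(\mathbb Z^d)$ is the limiting mean height of a uniform recurrent sandpile in a large box. The *density conjecture* of Dickman, Muñoz, Vespignani and Zapperi asserts that $\zeta_c=\zeta_s$.

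### Previous results

* Fey, Levine and Wilson [FLW] disproved the conjecture for the bracelet, flower and complete graphs. Their evidence for $\mathbb Z^2$ is numerical, as is the earlier evidence of Grassberger and Manna in dimensions four and higher (see [FLW]). On $\mathbb Z$ the conjecture is true.
* The general rigorous bounds are $d\le\zeta_c(\mathbb Z^d)\le 2d-1$, due to Meester–Quant and Fey–Redig; see [FMR, Theorem 3.1]. Hough, Jerison and Levine [HJL] proved $\zeta_c(\mathbb Z^2)<3$.
* Levine [L] proved that equality is restored when the initial heights tend to $-\infty$.
* Levine and Peres [LP, Theorem 1] proved that $\zeta_s(\mathbb Z^d)=d+(\xi-1)/2$, where $\xi$ is the expected number of neighbours of the origin on the infinite loop-erased random walk.

See [HJJM] for a recent account. To my knowledge, neither $\zeta_c\neq\zeta_s$ nor even $\zeta_c>d$ had been proved on any $\mathbb Z^d$.

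### The new result

**Theorem 1.** There are absolute constants $c_0>0$ and $d_0$ with the following property. If $d\ge d_0$ and $\lambda\le d+c_0/\sqrt d$, then the i.i.d. Poisson($\lambda$) sandpile stabilizes almost surely on $\mathbb Z^d$, and with probability tending to $1$ on $\mathbb Z_N^d$ as $N\to\infty$. Consequently
$$
\min\Big\{\zeta_c(\mathbb Z^d),\ \liminf_{N\to\infty}\zeta_c(\mathbb Z_N^d)\Big\}\ \ge\ d+\frac{c_0}{\sqrt d}\ \ge\ \zeta_s(\mathbb Z^d)+\frac{c_0}{2\sqrt d}.
$$

Thus both the infinite-volume and the torus form of the conjecture are false on every Euclidean lattice of large dimension. Our $d_0$ is very large, and the method does not settle $d=2$.

The last inequality follows from [LP]. Apart from its first step, every neighbour of $0$ on the loop-erasure of a simple random walk $(X_n)$ is visited at a time $n\ge3$. Hence
$$\xi-1\le\sum_{n\ge3}\mathbb P(X_n\sim0)=2d\sum_{n\ge4}\mathbb P(X_n=0)=O(1/d),$$
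by the classical expansion $\sum_{n\ge0}\mathbb P(X_n=0)=1+\frac1{2d}+O(d^{-2})$.

### Method

A moving toppling front orders the sites, and counting edges shows that it needs $d$ particles per site. This is the classical bound. We find a family of slopes for which a front also meets *traps*. These are unit squares on which every toppling order wastes a particle, and their density is at least of order $d^{-1/2}$. Sections 3–5 deduce that, with overwhelming probability, a front of such a slope cannot advance at a given place. Section 6 builds a global barrier that also contains the rare exceptional places.

Ordering sites by their last toppling is the idea behind Tardos's criterion and Dhar's burning test. Comparison with barriers follows the viewpoint of Fey–Levine–Peres and Pegden–Smart. The lattice properties in Section 3 are standard for submodular functions (Topkis). Section 6 uses a sparse-defect decomposition in the style of Gács, and is related in spirit to the pinning barriers of Dirr–Dondl–Scheutzow. We prove what we need from all of these.

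## 2. The local estimate

Throughout, $d$ is sufficiently large, $\sigma$ is i.i.d. Poisson($\lambda$) with $\lambda\in[d,d+1]$, and all constants, including those in $O(\cdot)$, are absolute. By monotonicity it suffices to treat $\lambda=d+c_0/\sqrt d$. We take $c_0=c_1/2$, with $c_1$ from Lemma 5.

Write $|x|$ for the sup norm, $\Lambda_n=\{x\in\mathbb Z^d:|x|\le n\}$, and $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. Set
$$
\kappa=10^{-11},\quad k=\lfloor\kappa\sqrt d\rfloor,\quad m=d-k,\quad L=d^{15},\quad s=d^{-20},\quad\eta=d^{-12},
$$
$$
\Theta=\Big(0,\tfrac2{4k},\tfrac3{4k},\dots,\tfrac k{4k},\underbrace{1,\dots,1}_{m}\Big),\qquad \sigma'=\sigma-m .
$$
The last $m$ coordinates are called *passive*, and $\bar x\in\mathbb Z^m$ denotes the passive part of $x$. The *passive $r$-ball* about $x$ consists of the sites $y$ that agree with $x$ in the first $k$ coordinates and satisfy $\|\bar y-\bar x\|_1\le r$. For fixed $r$ it has $O(d^r)$ points.

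A function $h:\mathbb Z^d\to\mathbb R$ is *admissible at $x$* if $h(x)-h(y)\notin\mathbb Z$ for all $y\sim x$, and
$$\sum_{y\sim x}\lceil h(x)-h(y)\rceil\le\sigma(x).\tag{1}$$
In particular $\Delta h(x)\ge-\sigma(x)$.

**Lemma 2.** For each finite legal toppling sequence there is a function $h$ that vanishes at untoppled sites, and is admissible and at least $3/4$ at toppled sites.

*Proof.* Let the sequence have length $n$. Let $u(x)$ be the number of topplings at $x$, and $\ell(x)$ the time of the last one, with $\ell(x)=0$ if there is none. Put $h=u-\ell/(4n)$. At a toppled site $x$ the final height $\sigma(x)+\Delta u(x)$ is at least $\#\{y\sim x:\ell(y)>\ell(x)\}$. Since $\lceil h(x)-h(y)\rceil=u(x)-u(y)+\mathbf 1\{\ell(y)>\ell(x)\}$, this is (1). ∎

Call a site $x$

* *low* if $\sigma(x)\le d-\sqrt d$;
* *bad* if $\sigma(x)>21d/20$, or if, for one of the two signs, fewer than $d/10$ of the sites $x\pm e_i$ ($i$ passive) are low;
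* *clean* if the passive $40$-ball about $x$ contains no bad site.

The probability of being low tends to $0.158\ldots$, so the probability of being bad is at most $e^{-cd}$.

Call $y\in\mathbb Z^m$ *marked* if $[-3L,3L]^k\times\{y\}$ contains a bad site. The origin is *regular* if:

**(R1)** $\sum_{y:\|y-x\|_1\le50}(\sigma(y)-3d)_+\le d\log^2d$ for every $x\in\Lambda_{3L}$.

**(R2)** Every $\ell^1$-ball of radius $500$ in $\mathbb Z^m$ with centre in $[-3L,3L]^m$ contains at most $d^5$ marked points.

A *contact at the origin* is a function $h$ together with a vector $p=\vartheta e_1\pm s\Theta$, where $\vartheta\in\mathbb R$ is arbitrary, such that
$$w(x)=h(x)-p\cdot x-s|x|/L$$
satisfies the following.

**(C1)** The origin is clean, $w(0)=0$, and $w\le0$ at all clean sites of $\Lambda_{2L}$.

**(C2)** $h$ is admissible at every $x\in\Lambda_{2L}$ with $w(x)\ge-1/4$.

**(C3)** $\sum_{y\in Y}w(y)_+\le100|Y|+d^{1/4}$ for every set $Y$ of neighbours of a site of $\Lambda_L$.

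The origin is *exceptional* if it is not regular or admits a contact. This depends only on $\sigma$ in $\Lambda_{4L}$. Regular and exceptional sites elsewhere are defined by translation.

**Proposition 3.** $\mathbb P(0\text{ is exceptional})\le\exp(-\tfrac12d\log^2d)$.

## 3. An obstacle problem and its traps

Fix $\theta=\theta_1e_1+\Theta$ with $\theta_1\in\mathbb R$. All estimates are uniform in $\theta_1$. A *block* $Q$ is a cube with $d^2$ sites on each side, lying in a slice $\mathbb Z^k\times\{y\}$. In this section, neighbours and edges are those within $Q$.

Consider the problem of minimizing
$$
\mathcal E(g)=\sum_{\text{edges }xy}\max\{g(x),g(y)\}-\sum_x\sigma'(x)g(x)
\quad\text{subject to}\quad\theta\cdot x\le g(x)\le\theta\cdot x+1 .
$$
We have $\mathcal E(g\vee g')+\mathcal E(g\wedge g')\le\mathcal E(g)+\mathcal E(g')$. Hence, for any pair of lower and upper obstacles, there is a largest minimizer, and it is monotone in the obstacles. Adding a constant to both obstacles adds that constant to it. It is therefore $1$-Lipschitz in the obstacles, in sup norm.

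Let $g$ be the largest minimizer. Call $x$ a *top* site if $g(x)=\theta\cdot x+1$, and a *bottom* site if $g(x)=\theta\cdot x$. The optimality conditions for this convex problem provide numbers $f(x,y)\in[0,1]$, for $x\sim y$, such that
$$
\begin{gathered}
f(x,y)+f(y,x)=1,\qquad f(x,y)=1\ \text{ if }g(x)>g(y),\\
\rho(x):=\sigma'(x)-\sum_{y\sim x}f(x,y)\ \text{ is positive only at top sites and negative only at bottom sites.}
\end{gathered}\tag{2}
$$
We choose $f$ by a fixed rule that commutes with translations of the block.

Let $S=\{r,r+e_i,r+e_j,r+e_i+e_j\}\subset Q$ with $2\le i<j\le k$, and put $\tau=\theta\cdot r+1$. We call $r$ the *root* of $S$. The three other vertices $x$ satisfy
$$\theta\cdot x+\tfrac12\le\tau\le\theta\cdot x+1-\tfrac1{2k}.\tag{3}$$
Let $\nu(x)=\#\{y\sim x:g(y)<\tau\}$. The square $S$ is a *trap* if:

**(T1)** $g=\tau$ on $S$, and $|g-\tau|>d^{-3}$ at every site outside $S$ adjacent to $S$.

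**(T2)** $\sigma'(r)>2k$, and $\sigma'(x)=\nu(x)+1$ at the three other vertices.

A trap is a connected component of a level set of $g$, so distinct traps are disjoint. The next lemma says that each trap costs one particle.

**Lemma 4.** Let $F:Q\to\mathbb R$ and $o(x)=\#\{y\sim x:F(y)<F(x)\}$. Assume that, for all $x\in Q$:

1. $F(x)\le\theta\cdot x+1$;
2. if $F(x)\ge\theta\cdot x-1$, then $F(y)\ne F(x)$ for all $y\sim x$;
3. if $F(x)>\theta\cdot x$, then $o(x)\le\sigma'(x)$.

Then $F\le g$. Moreover, let $0<t\le d^{-3}$, and let $D_Q$ be the set $\{F>g-t\}$ with all non-root trap vertices removed. Then
$$\sum_{x\in D_Q}(\sigma'(x)-o(x))\le\sum_{x\in D_Q}\big(\rho(x)-\mathbf 1\{x\text{ is the root of a trap}\}\big).$$

*Proof.* Suppose $A=\{F>g\}$ is nonempty. Raising $g$ slightly on $A$ is feasible. It changes $\mathcal E$ linearly, at rate
$$\#\{\text{edges inside }A\}+\#\{x\sim y:x\in A,\ y\notin A,\ g(y)\le g(x)\}-\sum_A\sigma' .$$
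Each pair in the second term has $F(y)\le g(y)\le g(x)<F(x)$. So the rate is at most $\sum_A(o-\sigma')\le0$, contradicting the maximality of $g$. Thus $F\le g$.

Let $D_0$ be $D_Q$ without the trap roots. Suppose $x\in D_0$, $y\notin D_0$ and $f(x,y)>0$, so that $g(y)\le g(x)$. Either $F(y)\le g(y)-t$, or $y$ lies in a trap and $F(y)\le g(y)<g(x)-d^{-3}$. In both cases $F(y)<F(x)$. Each edge inside $D_0$ contributes exactly $1$ both to $\sum_{D_0}o$ and to $\sum_{x\in D_0}\sum_yf(x,y)$. Therefore $\sum_{D_0}(\sigma'-o)\le\sum_{D_0}\rho$.

Now let $r\in D_Q$ be the root of a trap $S$. By (3), $\rho$ vanishes on $S\setminus\{r\}$. Summing the definition of $\rho$ over $S$ then gives $\rho(r)=\sigma'(r)-\nu(r)-1$.

Let $x$ maximize $F$ on $S$. Then $F(x)>\tau-d^{-3}$, so (T1) and $F\le g$ give $o(x)\ge\nu(x)+2$. By (T2), (3) and assumption 3, this forces $x=r$. Hence $\sigma'(r)-o(r)\le\rho(r)-1$. ∎

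**Lemma 5.** There is an absolute $c_1\in(0,1)$ such that, for all $\lambda\in[d,d+1]$, the expected number of traps in $Q$ is at least $c_1|Q|/\sqrt d$.

*Proof.* There are at least $k^2|Q|/3$ squares of the allowed form. It suffices to show that each one, say $S$, is a trap with probability at least $cd^{-3/2}$.

For $U\supset S$, let $g^U$ be the largest minimizer when both obstacles are replaced by $\tau$ on $U$. It does not depend on $\sigma|_U$. Call $x$ *resonant* if $\theta\cdot x$ is within $1/d$ of $\tau$ or of $\tau-1$. The numbers $\pm\theta_2,\dots,\pm\theta_k$ are $1/(4k)$-separated, so every site has at most four resonant neighbours.

Put $n_0=\lceil\log_2d\rceil$ and $\delta_n=2^nd^{-3}$. For $n\le n_0$, let $q_n$ be the maximum of
$$\mathbb P(|g^U(x)-\tau|\le\delta_n)$$
over $U\supset S$ with $|U|\le4+n$ and nonresonant $x\notin U$.

On this event $x$ touches neither obstacle. Also $\|g^U-g^{U\cup\{x\}}\|_\infty\le\delta_n$ by the Lipschitz property, because $g^U$ remains the largest minimizer when $x$ is pinned at $g^U(x)$. The optimality condition at $x$ therefore gives
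$$
\#\{y\sim x:g^{U\cup\{x\}}(y)<\tau-\delta_{n+1}\}\le\sigma'(x)\le\#\{y\sim x:g^{U\cup\{x\}}(y)\le\tau+\delta_{n+1}\}.
$$
Both bounds are independent of $\sigma(x)$, whose atoms are at most $d^{-1/2}$. Their difference counts the neighbours with $|g^{U\cup\{x\}}-\tau|\le\delta_{n+1}$. Separating pinned, resonant and other neighbours, we get for $n<n_0$
$$q_n\le d^{-1/2}\big(1+(4+n)+4+2kq_{n+1}\big).$$
Since $2kd^{-1/2}\le1/2$ and $q_{n_0}\le1$, it follows that $q_0\le21d^{-1/2}$.

The square has at most $8k$ outside neighbours. So, except with probability $168\kappa$, all nonresonant ones satisfy $|g^S-\tau|>d^{-3}$.

There are at most $16$ resonant outside neighbours $x$. If $\theta\cdot x$ is near $\tau$, require $\sigma'(x)>2k$, which forces $g^S(x)=\theta\cdot x+1$. If $\theta\cdot x$ is near $\tau-1$, require $\sigma'(x)<0$, which forces $g^S(x)=\theta\cdot x$. These requirements are independent, and each has probability at least $1/3$. Hence $g^S$ satisfies (T1) with probability at least $3^{-16}-168\kappa\ge3^{-17}$.

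This event is determined by $\sigma$ off $S$. Given those values, (T2), with $\nu$ computed from $g^S$, has probability at least $cd^{-3/2}$ by Stirling's formula. It remains to show that $g=g^S$ when both hold.

Take $f=1/2$ on the four edges of $S$, and elsewhere take the multipliers of the pinned problem. Then $(g^S,f)$ satisfies (2) on all of $Q$. With the resulting $\rho$,
$$\mathcal E(g)\ge-\sum\rho g\ge-\sum\rho g^S=\mathcal E(g^S).$$
Since $g^S$ is feasible by (3), equality holds throughout. Thus $g^S$ is a minimizer, so $g\ge g^S$. Equality in the first step forces $g$ to be constant on $S$. As $g(r)\le\tau$, we get $g=\tau$ on $S$, and hence $g=g^S$. ∎

## 4. A local flow in the passive directions

For a function $J$ on the forward passive edges $(x,x+e_i)$, write
$$\operatorname{div}J(x)=\sum_{i\text{ passive}}\big(J(x,x+e_i)-J(x-e_i,x)\big).$$

**Lemma 6.** Let $(X(y))_{y\in\mathbb Z^m}$ be i.i.d. with $\mathbb EX\le-2/d$. Suppose $X$ can be coupled with $\sigma(0)$ so that $|X-(\sigma(0)-d)|\le k+2$. Then there are $J_0$, with values in $[0,1]$, and a set of *failure sites* contained in $\{X>0\}$, such that:

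1. $J_0(x,y)>0$ only if $X(x)>0>X(y)$;
2. $\operatorname{div}J_0\ge0$ at failure sites, and $\operatorname{div}J_0\ge X$ at all other sites;
3. failure at a site depends only on $X$ within $\ell^1$-distance $19$, and has probability at most $\exp(-d^{1/10})$.

*Proof.* Put $\alpha=d^{-1/10}$, and choose disjoint sets $I_1,\dots,I_{18}$ of $m'=\lfloor m/18\rfloor$ directions each. Start with $a_1=\min(X_+,d^{3/5})$ and $b_1=\min(X_-,d^{3/5})$. Both have mean at least $\sqrt d/3$. The truncation acts with probability at most $\exp(-cd^{1/5})$, and changes the means by $o(d^{-2})$.

Given stationary fields $a_j,b_j$, with means $\bar a_j,\bar b_j$, define
$$A_j(y)=\frac1{m'\bar a_j}\sum_{i\in I_j}a_j(y-e_i),\qquad B_j(y)=\frac1{m'\bar b_j}\sum_{i\in I_j}b_j(y+e_i).$$
Let $\hat A_j,\hat B_j$ be these numbers clipped to $[1-\alpha/2,1+\alpha/2]$. For $j\le17$ set
$$a_{j+1}=a_j\big(1-(1-\alpha)\hat B_j\big),\qquad b_{j+1}=b_j\big(1-(1-\alpha)(\bar a_j/\bar b_j)\hat A_j\big).$$
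We claim that for $j\le18$,
$$0\le a_j/\bar a_j,\ b_j/\bar b_j\le3^jd^{1/10},\qquad\bar b_j-\bar a_j\ge2/d-j/d^2.\tag{4}$$

This holds for $j=1$. Assume it for $j$. The pair $(a_j,b_j)(y)$ depends only on $X$ in the coset of $y$ generated by the directions in $I_1,\dots,I_{j-1}$. So its values at $y$ and at the sites $y\pm e_i$, $i\in I_j$, are independent. By Hoeffding's inequality, clipping occurs at $y$ in stage $j$ with probability at most $\exp(-cd^{3/5})$.

Without clipping, both means would decrease by exactly $(1-\alpha)\bar a_j$. This gives the second part of (4) for $j+1$. Each of the two multiplying factors lies in a deterministic interval $[\beta-\alpha/2,\beta+\alpha/2]$ with $\beta\ge\alpha$, whose endpoints have ratio at most $3$. This gives the first part.

Along $(y,y+e_i)$, for $i\in I_j$, send the amount
$$\gamma_j\,\frac{a_j(y)\,b_j(y+e_i)}{m'\bar b_j},\qquad\gamma_1=\dots=\gamma_{17}=1-\alpha,\quad\gamma_{18}=2 .$$
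By (4) this is $O(d^{-3/10})\le1$.

Call $y$ *spoiled* if truncation or any clipping occurs at $y$. At an unspoiled site, stage $j\le17$ has outflow $a_j-a_{j+1}$ and inflow $b_j-b_{j+1}$. Also $\bar a_{18}=O(d^{3/5}\alpha^{17})=o(1/d)$, while $\bar b_{18}\ge1/d$. So stage $18$ has outflow at least $a_{18}$ and inflow at most $b_{18}$. In total, the outflow is at least $X_+$ and the inflow is at most $X_-$.

Obtain $J_0$ by deleting the flow on all edges touching spoiled sites. Declare $y$ a failure site if $X(y)>0$ and $y$ or one of its neighbours is spoiled. All three assertions follow. ∎

## 5. Proof of Proposition 3

### 5.1. Probabilistic preparation

Tile each slice $\mathbb Z^k\times\{y\}$ by blocks, using a uniformly random shift of the standard tiling. The shifts are independent of each other and of $\sigma$.

For each $\theta_1\in L^{-1}\mathbb Z$ with $|\theta_1|\le1/(2s)+1$, solve the obstacle problem in every block. There are at most $d^{36}$ such values. Put
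$$X(x)=\rho(x)-\mathbf 1\{x\text{ is the root of a trap}\}+d^{-1}\mathbf 1\{x\text{ is low}\}.$$
A low site has $\rho\le\sigma'<-1$, so it is a bottom site. A trap root has $\rho\ge1$. Hence $X$ is positive only at top sites and negative only at bottom sites. Also $|X-(\sigma-d)|\le k+2$.

When the first $k$ coordinates are fixed, $X$ is i.i.d. in the passive coordinates. A block has $k(1-d^{-2})|Q|$ edges. Averaging over the shift, and using (2) and Lemma 5, gives
$$\mathbb EX\le(\lambda-d)+\frac k{d^2}-\frac{c_1}{\sqrt d}+\frac1d\le-\frac2d .$$
Apply Lemma 6 in each copy of $\mathbb Z^m$, and consider the following event.

**(R3)** For each of our values of $\theta_1$, every passive $432$-ball centred in $\Lambda_{2L}$ contains at most $d^{42}$ failure sites.

We bound the probabilities that (R1)–(R3) fail at a given ball.

* Since $\mathbb Ee^{(\sigma(0)-3d)_+}\le1+e^{-d}$, a given sum in (R1) is too large with probability at most $2e^{-d\log^2d}$.
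* A ball violating (R2) contains $d^2$ marked points at mutual distances at least $3$. Such points are marked independently, each with probability at most $(6L+1)^ke^{-cd}\le e^{-cd/2}$. So the probability is at most $(d^{501}e^{-cd/2})^{d^2}$.
* A ball violating (R3) contains $d^2$ failure sites at mutual distances at least $39$. So the probability is at most $(d^{433}e^{-d^{1/10}})^{d^2}$.

There are $e^{O(d\log d)}$ choices of centre and of $\theta_1$. Thus (R1)–(R3) hold except with probability $\frac12\exp(-\frac12d\log^2d)$.

The reflection $x\mapsto-x$ exchanges the two signs in the definition of a contact. So it suffices to prove the following deterministic statement: *under (R1)–(R3) there is no contact with $p=\vartheta e_1+s\Theta$.* Suppose that there is one.

### 5.2. Rescaling

Subtracting an integer multiple of $x_1$ from $h$ preserves admissibility, so we may assume $|\vartheta|\le1/2$. Choose $\theta_1$ from our list with $|\theta_1-\vartheta/s|\le1/L$. Define
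$$
H=h/s+1,\qquad\varphi(x)=(\vartheta/s-\theta_1)x_1+2|x|/L,
$$
$$
v(x)=H(x)-\theta\cdot x-1-\varphi(x)=w(x)/s-|x|/L .
$$
The function $\varphi$ varies by at most $\eta$ on any set of diameter at most $3d^2$.

Call $x\in\Lambda_{2L}$ *clear* if $\bar x$ has $\ell^1$-distance more than $40$ from all marked points. Clear sites are clean. Call $x$ *special* if $\bar x$ is within $\ell^1$-distance $42$ of a marked point, or if $x$ is a failure site. By (R2) and (R3), each passive $432$-ball centred in $\Lambda_{2L}$ contains $O(d^{47})$ special sites.

Put
$$T_t=\{x\in\Lambda_{2L}:x\text{ is clear and }v(x)\ge-t\}.$$
By (C1), $T_t\subset\Lambda_{L/2}$ for $t\le d^{-3}$.

### 5.3. Near-contact sets are locally large

**Lemma 7.** If $x\in\Lambda_{L/2}$ is clean and $v(x)\ge-t$, where $0\le t\le d^{-3}$, then the passive $432$-ball about $x$ contains at least $cd^{54}$ points of $T_{t+\eta}$.

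*Proof.* Put $G(x)=H(x)-\theta\cdot x$. We first prove a one-step statement.

*Let $x\in\Lambda_{L-1}$ be a site that is not bad, with $v(x)\ge-1$. Let $I$ be a set of at most $3d^{1/4}$ passive coordinates. Then $G(x+u)\ge G(x)$ for some $u$ of the form $\pm e_i$ or $e_i\pm e_j$, where $i\ne j$ are passive and outside $I$.*

Suppose not. Let $x'$ be either $x$, or a site $x+e_i$ with $i\notin I$ passive and $H(x+e_i)>H(x)$. Then $v(x')\ge-3$, so $w(x')\ge-1/4$ and $h$ is admissible at $x'$.

Take a passive $j\notin I$, with $j\ne i$ in the second case. Our supposition gives
$$H(x'-e_j)<H(x'),\qquad H(x'+e_j)<H(x')+2 .$$
So direction $j$ contributes at least $1$ to the sum (1) at $x'$. It contributes at least $2$ if $H(x'+e_j)<H(x')$.

There remain at most $2k+2|I|+2$ neighbours $y$, and each contributes at least $-1-w(y)_+$. By (C3) and the choice of $k$,
$$\sigma(x')\ge d-\tfrac12\sqrt d+\#\{j\text{ as above}:H(x'+e_j)<H(x')\}.\tag{5}$$
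For $x'=x$, this bounds the last count by $d/20+\sqrt d$. At least $d/10$ of the forward passive neighbours of $x$ are low. So some low $x+e_i$, with $i\notin I$, has $H(x+e_i)>H(x)$. But (5) at that site says that it is not low. This proves the one-step statement.

Call such a $u$ a *move*. Starting from the given clean site, construct a random path of $216$ moves, abandoning it if it reaches a bad site. At each step, use the statement repeatedly to find $\lfloor d^{1/4}\rfloor$ moves whose supports are disjoint from one another and from those of the moves already made. Choose one of them uniformly. Along the path $G$ does not decrease, so $v\ge-t-\eta$.

A given endpoint can be produced by only $O(1)$ sequences of $n\le216$ disjointly supported moves. It therefore has probability $O(d^{-n/4})$ at step $n$. Cleanness excludes bad sites for $n\le20$. For $n\ge21$, (R2) bounds the probability of a bad site by $O(d^{5-n/4})=o(1)$.

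Hence the path is completed with probability $1-o(1)$, and it has at least $cd^{54}$ possible endpoints. Only $O(d^{47})$ of these are not clear. ∎

Applying the lemma at the origin shows that $T_\eta\neq\varnothing$. Since $\log|\Lambda_{2L}|\le d^2$ and $d^{-3}/\eta=d^9$, the pigeonhole principle gives $t\in[3\eta,d^{-3}-\eta]$ with
$$|T_{t+\eta}|\le(1+d^{-5})\,n,\qquad n:=|T_{t-2\eta}|>0 .$$
Fix this $t$. Count the pairs consisting of a special point of $T_t$ and a point of $T_{t+\eta}$ in its passive $432$-ball. By Lemma 7,
$$cd^{54}\,\#\{x\in T_t\text{ special}\}\le O(d^{47})\,|T_{t+\eta}| .$$
Let $\mathcal B$ be the set of points of $T_t$ that are special or lie outside $T_{t-2\eta}$. We have shown that
$$|\mathcal B|\le2d^{-5}n.\tag{6}$$

### 5.4. Comparing two flows

On forward passive edges define $J(x,y)=\mathbf 1\{H(x)>H(y)\}$.

Call a block *used* if it meets $\Lambda_L$ and its passive coordinate has $\ell^1$-distance more than $41$ from all marked points. All sites in or adjacent to a used block $Q$ are clear. Let $\varphi_Q$ be the maximum of $\varphi$ over these sites, and let $F_Q=H-\varphi_Q$. By (C1),
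$$F_Q(y)\le\theta\cdot y+1\quad\text{for all $y$ in or adjacent to }Q.\tag{7}$$

Suppose $x\in Q$ and $F_Q(x)\ge\theta\cdot x-1$. Then $v(x)\ge-2$, so $h$ is admissible at $x$. By (7), each neighbour $y$ satisfies $h(y)-h(x)\le s(|\theta|+2)<1$, so every term of (1) is nonnegative. Exactly $m+\operatorname{div}J(x)$ passive neighbours are lower than $x$. With $o(x)$ the number of lower neighbours in $Q$, we obtain
$$\operatorname{div}J(x)\le\sigma'(x)-o(x).\tag{8}$$
If moreover $F_Q(x)>\theta\cdot x$, then (7) shows that $J$ has no inflow at $x$. In that case (8) gives $o(x)\le\sigma'(x)$.

Thus Lemma 4 applies to $F_Q$. Let $D$ be the union of the sets $D_Q$ over the used blocks. By (8) and Lemma 4,
$$\sum_D\operatorname{div}J\le\sum_DX-d^{-1}\#\{x\in D\text{ low}\}.$$
Every top site of $D$ belongs to $T_t$. Hence every failure site in $D$ belongs to $\mathcal B$. Since $X\le d^2$ on $D$ by (R1), Lemma 6 gives
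$$\sum_D\operatorname{div}(J_0-J)\ge d^{-1}\#\{x\in D\text{ low}\}-d^2|\mathcal B|.\tag{9}$$

We now estimate both sides. Note that a nonspecial point of $T_t$ lies in a used block, as does each of its passive neighbours.

*There are many low sites in $D$.* Let $x\in T_t\setminus\mathcal B$. Then $J$ has no inflow at $x$, so by (8) its outflow is at most $\sigma'(x)\le d/20+k<d/10$. Thus some low forward passive neighbour $y$ has $H(y)\ge H(x)$. It is a bottom site, so $g(y)=\theta\cdot y=\theta\cdot x+1$. If $Q'$ is its block, then
$$F_{Q'}(y)-g(y)\ge v(x)-\eta\ge-t+\eta .$$
By (3), a bottom site lies in no trap. Hence $y\in D$. Each $y$ arises from at most $d$ sites $x$, so by (6)
$$\#\{y\in D\text{ low}\}\ge n/(2d).\tag{10}$$

*The left side of (9) is small.* It equals the sum, over forward passive edges $(x,y)$, of
$$(\mathbf 1_D(x)-\mathbf 1_D(y))\,(J_0-J)(x,y).$$
Each term is at most $1$. We show that a positive term forces $x\in\mathcal B$.

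* Suppose $x\in D$, $y\notin D$, $J_0>0$ and $J=0$. Then $x$ is a top site, so $x\in T_t$. Also $y$ is a bottom site with $H(y)\ge H(x)$. If $x\notin\mathcal B$, the preceding computation gives $y\in D$, a contradiction.

* Suppose $x\notin D$, $y\in D$ and $J=1$. Let $Q'$ be the block of $y$. Then $x$ is clear and
$$H(x)>H(y)>\theta\cdot y+\varphi_{Q'}-t\ge\theta\cdot x+1+\varphi(x)-t,$$
so $x\in T_t$. If $x$ is not special, it lies in a used block $Q$. Since $x\notin D_Q$, either $F_Q(x)\le g(x)-t$ or $x$ is a non-root trap vertex. In both cases $F_Q(x)\le\theta\cdot x+1-t$, using $F_Q\le g$ and (3) in the second. So $v(x)\le-t+\eta$, and $x\notin T_{t-2\eta}$.

The left side of (9) is therefore at most $d|\mathcal B|$. Together with (6) and (10), this gives
$$\frac n{2d^2}\le(d+d^2)\cdot2d^{-5}n,$$
which is false for large $d$. Proposition 3 is proved. ∎

## 6. The global barrier

### 6.1. Sorting exceptional sites by scale

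Let $R_0=d^{60}$ and $R_{n+1}=R_n^{11}$. Let $E_0$ be the set of exceptional sites. Put $x\in E_{n+1}$ if either

* $\sigma>R_n$ somewhere in $x+\Lambda_{2R_n}$, or
* $x+\Lambda_{R_{n+1}/2}$ contains $23$ points of $E_n$ at mutual distances greater than $2R_n$.

The event $\{x\in E_n\}$ depends only on $\sigma$ in $x+\Lambda_{R_n}$. Its probability $p_n$ satisfies
$$p_{n+1}\le(5R_n)^de^{2d-R_n}+(R_n^{12d}p_n)^{23}.$$
By Proposition 3 and induction, using $12\cdot23>11\cdot24$,
$$p_n\le R_n^{-24d}.\tag{11}$$

The *level* of an exceptional site $x$ is the least $n$ with $x\notin E_{n+1}$, if there is one. A site of level $n$ lies in $E_n$. Call a site *protected* if it is clean and, for every $n$, no site of level $n$ lies within distance $R_{n+1}$ of it.

**Lemma 8.** Suppose every exceptional site has a level and the origin is protected. For each finite $V\subset\mathbb Z^d$ there are functions $Z$ and $\Phi\ge|Z|$ with the following properties.

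**(B1)** $Z(0)=0$, $Z$ is $2d^{-19}$-Lipschitz, and $\Phi=|Z|$ wherever $|Z|<1$.

**(B2)** $\Delta\Phi\le1$ everywhere, and $\Delta\Phi(x)\le-\sigma(x)-d^3$ at every exceptional $x\in V$.

**(B3)** If $|Z(x)|>1/8$, there is $p=\vartheta e_1\pm s\Theta$ such that
$$\Phi(x+y)\le\Phi(x)+p\cdot y+s|y|/L\quad\text{for all }y\in\Lambda_{3L}.$$

*Proof.* Among the sites of level $n$ in $V$, choose a maximal set of *centres* at mutual distances greater than $2R_n$. A centre $a$ of level $n$ is not in $E_{n+1}$. So $\sigma\le R_n$ on $a+\Lambda_{2R_n}$, and fewer than $23$ centres of level $n$ lie within distance $R_{n+1}/2$ of $a$. Colour the centres greedily with colours $1,\dots,23$ so that centres of the same level $n$ and the same colour are more than $R_{n+1}/2$ apart.

*Construction of $Z$.* Start with $Z(x)=s\Theta\cdot x$. Process the finitely many centres in order of decreasing level and, within a level, of increasing colour. For a centre $a$ of level $n$ and colour $q$, write $R=R_n$ and add to $Z$ the function
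$$\pm10^{-q}R^9\,\big(1-|x-a|/R^{10}\big)_+ ,$$
with the sign of the current value of $Z(a)$ (either sign if it is zero).

Corrections of the same level and colour have disjoint supports. So the total correction is $R_0^{-1}$-Lipschitz. It vanishes at the protected origin.

Just after $a$ is processed, $|Z(a)|\ge10^{-q}R^9$. Later corrections change $Z(a)$ by at most $10^{-q}R^9/9+R$. Hence the final function satisfies
$$|Z|\ge1\quad\text{on }a+\Lambda_{2R^8}.\tag{12}$$

*Construction of $\Phi$.* Let $\psi_R$ be the even, compactly supported $C^1$ function with $\psi_R''(t)=-R^2$ for $|t|<3R$, with $\psi_R''(t)=1/R$ for $3R<|t|<3R+3R^4$, and with $\psi_R=0$ beyond. Then $0\le\psi_R\le10R^7$.

Let $\chi_R:\mathbb R^{d-1}\to[0,1]$ be $R^{-8}$-Lipschitz, equal to $1$ on the sup-norm ball of radius $3R$, and zero outside radius $3R+R^8$. To the centre $a$ attach the bump
$$\beta_a(x)=\psi_R(x_1-a_1)\,\chi_R(x_2-a_2,\dots,x_d-a_d),$$
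and set $\Phi=|Z|+\sum_a\beta_a$. Property (B1) follows from (12).

For $y\in\Lambda_{3L}$,
$$\beta_a(x+y)-\beta_a(x)-y_1\partial_1\beta_a(x)\le\frac{y_1^2}{2R}+\frac{10|y|}R\le\frac{2L|y|}R .$$
At most one bump of each level and colour meets $x+\Lambda_{3L}$. So these errors sum to at most $d^{-40}|y|$. If $|Z(x)|>1/8$, then $Z$ has constant sign on $x+\Lambda_{3L}$. Since $d^{-40}+R_0^{-1}\le s/L$, this gives (B3).

The same estimate shows that $|Z|$ plus any subcollection of the bumps has Laplacian at most $1$. Finally, an exceptional $x\in V$ lies within $2R$ of a centre $a$ of its own level. There $\Delta\beta_a(x)=-R^2$ and $\sigma(x)\le R$. This proves (B2). ∎

### 6.2. Protected sites do not topple

**Proposition 9.** If every exceptional site has a level, then no finite legal sequence topples a protected site.

*Proof.* Suppose some finite legal sequence topples a protected site, which we take to be the origin. Apply Lemma 8 with $V$ the set of sites it topples.

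Stop the sequence just after the first toppling of a clean site with $|Z|\le1/4$, and call that site $x_*$. It exists because the origin is such a site. Let $h$ be given by Lemma 2 for the stopped sequence. Then $h(x_*)-\Phi(x_*)\ge1/2$, while $h-\Phi\le0$ at untoppled sites. So
$$t_*=\max_{x\text{ clean}}(h-\Phi)(x)\ge\tfrac12$$
is attained at a toppled clean site $x_0$. We will show that $x_0$ is not exceptional and yet admits a contact.

Put $W=(h-\Phi-t_*)_+$ and $M=\max W$. The function $W$ has finite support and vanishes at clean sites. Wherever $h-\Phi\ge t_*$, the site has toppled, so $\Delta W\ge-\sigma-\Delta\Phi$ there. Elsewhere $\Delta W\ge0$. By (B2),
$$\Delta W\ge-\sigma-1\ \text{ everywhere},\qquad\Delta W\ge d^3\ \text{ at exceptional sites with }h-\Phi\ge t_*.\tag{13}$$

*Step 1: bounding $W$.* Let $x$ be regular, and start a simple random walk in $x+\Lambda_{2L}$. With probability $1-O(d^{-1/2})$, its first $46$ steps use distinct passive coordinates. Each endpoint reached in this way has probability $O(d^{-46})$, and by (R2) only $O(d^{45})$ of them are not clean. So, if $K$ is the transition operator, $K^{46}W=O(d^{-1/2})M$ on $x+\Lambda_{2L}$.

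By (13), $W\le KW+(\sigma+1)/(2d)$. Iterating gives
$$W\le K^{46}W+70+\frac1{2d}\sum_{j=0}^{45}K^j(\sigma-3d)_+ .$$
Let $Y$ be a single site of $x+\Lambda_L$, or a set of neighbours of such a site. Since $K$ is doubly stochastic, (R1) yields
$$\sum_{y\in Y}W(y)\le\big(70+O(d^{-1/2})M\big)|Y|+23\log^2d.\tag{14}$$

If $M>0$, a maximizer of $W$ is not exceptional by (13), so it is regular. Applying (14) to that site gives $M=O(\log^2d)$. Therefore $\Delta W(x_0)\le2dM<d^3$, and (13) shows that $x_0$ is not exceptional. In particular, (14) holds around $x_0$, with right side at most $71|Y|+23\log^2d$.

*Step 2: constructing a contact at $x_0$.* Use the function $y\mapsto h(x_0+y)-h(x_0)$, so that
$$w(y)=h(x_0+y)-h(x_0)-p\cdot y-s|y|/L .$$

Suppose first that $|Z(x_0)|>1/8$, and take $p$ from (B3). Then $w(y)\le(h-\Phi-t_*)(x_0+y)$ on $\Lambda_{3L}$. This gives (C1) and, by (14), (C3). If $w(y)\ge-1/4$, then $h(x_0+y)\ge1/4$, so that site has toppled. This gives (C2).

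Suppose instead that $|Z(x_0)|\le1/8$, and take $p=s\Theta$. By (B1), on $x_0+\Lambda_{3L}$ we have $\Phi=|Z|\le1/4$, and $\Phi$ varies by $o(1)$. By the stopping rule, $x_0=x_*$ and no other clean site of this box has toppled. On $\Lambda_{3L}$ we have
$$w(y)=h(x_0+y)-h(x_0)+o(1),\qquad h(x_0)\ge3/4 .$$
So $w<-1/4$ at untoppled sites, which gives (C1) and (C2). Also $w(y)\le W(x_0+y)+o(1)$, so (14) gives (C3).

In both cases $x_0$ admits a contact, contradicting Step 1. ∎

### 6.3. Proof of Theorem 1

If a configuration does not stabilize, then every site topples in the parallel dynamics, since the neighbours of a site that topples infinitely often do so as well. Each such toppling depends on only finitely many earlier ones, so it occurs in a finite legal sequence. By Proposition 9, a configuration therefore stabilizes whenever every exceptional site has a level and some site is protected.

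**The lattice.** By (11), almost surely every exceptional site has a level. The probability that the origin is not protected is at most
$$O(d^{40})e^{-cd}+\sum_{n\ge0}(3R_{n+1})^dR_n^{-24d}<\tfrac12.\tag{15}$$
So stabilization has positive probability. It is a translation-invariant event, so it has probability one.

**The torus.** Lift the configuration on $\mathbb Z_N^d$ periodically to $\mathbb Z^d$. The parallel dynamics lifts too, so it suffices to show that the lift stabilizes.

Let $n_N$ be the largest $n$ with $2R_n<N$. For $n\le n_N$, the event $\{x\in E_n\}$ has the same probability as in the i.i.d. model. Hence
$$\mathbb P(E_{n_N}\ne\varnothing)\le N^dR_{n_N}^{-24d}\le2^dR_{n_N}^{-13d}\longrightarrow0 .$$
With probability tending to one, every exceptional site thus has a level, and this level is less than $n_N$.

Fix integers $j$ and $n_1$, and choose $j$ torus sites whose mutual distances tend to infinity with $N$. For each of them, consider the event that it is clean and has distance more than $R_{n+1}$ from $E_n$ for all $n<n_1$. For large $N$ these $j$ events are independent, and by (15) each has probability at least $1/2$. So the probability that none of the $j$ sites is protected is at most
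$$2^{-j}+j\sum_{n\ge n_1}(3R_{n+1})^dR_n^{-24d}+o(1).$$
Let $N\to\infty$, then $n_1\to\infty$, then $j\to\infty$. The torus configuration stabilizes with probability tending to one.

Finally, $\zeta_c(\mathbb Z_N^d)$ is at least $\lambda$ times this probability, so $\liminf_N\zeta_c(\mathbb Z_N^d)\ge d+c_0/\sqrt d$. ∎
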